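# Diffusion and recurrence for the planar random Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a billiard particle among stationary ergodic convex scatterers in the plane converges to a nondegenerate Brownian motion, for almost every realization of the scatterers. The size and density of the scatterers are fixed. We assume uniform curvature bounds, a minimal distance between scatterers, and finite moments for the longest free flight from a scatterer. We also prove that every finite horizon Lorentz gas with these geometric bounds is recurrent and ergodic. Both results follow from a Poincaré inequality that makes the Hopf argument quantitative.

## 1. Introduction

### 1.1 Results

Fix $\kappa\in(0,1)$. A *configuration* $\omega$ is a nonempty family of compact convex scatterers $O_i\subset\mathbb R^2$ with $C^3$ boundaries such that
$$\kappa\le K\le \kappa^{-1},\qquad |dK/dr|\le\kappa^{-1},\qquad \operatorname{dist}(O_i,O_j)\ge\kappa\quad(i\ne j).\tag{G}$$
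Here $K$ is curvature and $r$ is arclength. Let $z_i$ be the centroid, or *centre*, of $O_i$. Let $H_i$ be the supremum of the lengths of segments that start on $\partial O_i$ and meet the interior of no scatterer. The horizon is *finite* if $\sup_iH_i<\infty$.

A particle moves at unit speed outside the scatterers and reflects elastically. Its position at time $t$ is $q(t)$.

**Theorem A.** *Let $\mathbb P$ be a law on configurations that is invariant and ergodic under the translations of $\mathbb R^2$, or of a lattice. Suppose that*
$$\mathbb E\sum_{|z_i|\le R}H_i^p<\infty\qquad\text{for all }p,R\ge1.$$
*Then there is a deterministic positive definite matrix $\Sigma$ with the following property. For $\mathbb P$-almost every $\omega$, and every initial law absolutely continuous with respect to Liouville measure, the process $(n^{-1/2}q(nt))_{t\ge0}$ converges in law in $C([0,\infty),\mathbb R^2)$ to Brownian motion with covariance $\Sigma$.*

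No mixing of $\mathbb P$ is assumed, and there is no small parameter. The theorem covers the following models.

- **Every ergodic finite horizon gas satisfying (G).** This includes the random Lorentz gas of Demers and Liverani [DL1, §8.5] with its gates permanently open.
- **Amorphous gases of discs at arbitrarily low density.** Centre discs of radius $r_0$ at a Matérn hard-core thinning of a Poisson process, or at an ergodic hard-core Gibbs process, with exclusion distance greater than $2r_0$. A free segment of length $t$ from a bounded set forces one of $O(t)$ fixed $r_0\times t$ rectangles to contain no centre. By finite range dependence or the Gibbs property, this has probability $O(te^{-ct})$.

Some hypothesis on free flights is needed, since periodic gases with infinite horizon are superdiffusive [SV].

The second result concerns individual configurations. Let $M_i=\partial O_i\times[-\pi/2,\pi/2]$, with coordinates $(r,\varphi)$, where $\varphi$ is the angle between the outgoing velocity and the normal. The collision map $T$ of $M=\bigsqcup M_i$ preserves the infinite measure $d\mu=\cos\varphi\,dr\,d\varphi$. Call a configuration *tempered* if $\sum_{|z_i|\le R}H_i^p=O(R^2)$ for every $p\ge1$. Finite horizon configurations are tempered. By the ergodic theorem, so is almost every configuration in Theorem A.

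**Theorem B.** *For every tempered configuration, $T$ is conservative and ergodic. Moreover, fix a scatterer $O_0$. Let $p_R$ be the measure of the points of $M_0$ that fail to return to $O_0$ before hitting some $O_j$ with $1+|z_j-z_0|\ge R$. Then $p_R\asymp 1/\log R$ as $R\to\infty$.*

We do not treat overlapping or arbitrarily close scatterers, such as unthinned Poisson discs, or dimensions above two.

### 1.2 Previous results

For periodic gases with finite horizon, the invariance principle is due to Bunimovich, Sinai and Chernov [BS, BSC]. Recurrence is due to Conze [Co] and Schmidt [Sch]. Dolgopyat, Szász and Varjú [DSV] extended the invariance principle to local perturbations of periodic gases.

For random gases, Lutsko and Tóth [LT] proved an invariance principle in a simultaneous Boltzmann–Grad limit; see also [MW]. At fixed density, Aimino and Liverani [AL] proposed an approach through walks in random environment. Demers and Liverani [DL1] proved loss of memory for a modified gas whose "lazy gates" confine the particle to each cell for many collisions. They later proved a central limit theorem for sequential billiards [DL2]. Their 2026 survey [DL3, §5.6.3] describes the diffusion problem as follows: "If the periodic structure is missing across all space, no results are available."

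Lenci proved that recurrent finite horizon gases are ergodic [L1], and that recurrence is Baire generic in his ensembles [L2]. He conjectured almost sure recurrence for i.i.d. ensembles [L2, Conjecture 4.1]. Under (G), Theorem B gives recurrence for every member of such an ensemble. It also verifies the recurrence hypothesis in the K-mixing theorem of Canestrari and Lenci [CL].

### 1.3 Method

We use no decay of correlations. Let $F$ depend only on the future of the orbit, and let $u$ be its conditional expectation given the past. Theorem C in Section 3 bounds the spatial oscillation of $u$ by the time increments of $u$ and $F$. Together with time reversal, it plays the role that ellipticity plays for a divergence form operator.

Section 2 adapts classical billiard estimates [BSC, CM]. We prove them because we need them for Lipschitz curves and unbounded free flights. Section 4 is modelled on capacity bounds for nonreversible Markov chains [GL]. Section 5 follows the resolvent method for random walks in random environment [KV, KT] and uses a planar grid argument in the spirit of [BB].

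In Sections 2 and 3, positive constants $C,c$, including exponents, depend only on $\kappa$ and may change from line to line.

## 2. Billiard estimates

### 2.1 The local horizon

By (G), scatterers have bounded diameter, and a disc of radius $R\ge1$ contains at most $CR^2$ centres. Put
$$D_{ij}=1+|z_i-z_j|,\qquad L_i=2+\sup_jH_jD_{ij}^{-1/2}.$$
Then $D_{ik}\le D_{ij}D_{jk}$ and $H_j\le L_j\le L_iD_{ij}^{1/2}$. Summing the inequality $(L_i-2)^p\le\sum_jH_j^pD_{ij}^{-p/2}$ for $p>4$ shows that tempered configurations satisfy
$$\sum_{|z_i|\le R}L_i^p=O(R^2)\qquad\text{for every }p.\tag{2.1}$$
Until Section 4 we assume only that the $L_i$ are finite.

For $x\in M_i$, define $i_n$ by $T^nx\in M_{i_n}$. One flight increases $D_{i\,i_n}^{1/2}$ by at most $CL_i$. Hence
$$D_{i\,i_n}+L_{i_n}\le CL_i^2(n+1)^2.\tag{2.2}$$

### 2.2 Cones and distortion

Time reversal $I(r,\varphi)=(r,-\varphi)$ preserves $\mu$, and $ITI=T^{-1}$. Let $d$ be Euclidean distance on each cylinder $M_i$. The direction $\psi$ of the outgoing velocity satisfies $d\psi=K\,dr+d\varphi$.

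Fix a small angle $\alpha_0=\alpha_0(\kappa)$. A *u-vector* is a vector within angle $\alpha_0$ of the quadrant $\{dr\ge0,\ d\varphi\ge0\}$. For a u-vector $v$,
$$d\psi\asymp|v|,\qquad \xi:=\cos\varphi\,\frac{dr}{d\psi}\in[-\kappa/2,C].$$
A *u-curve* is a Lipschitz arc that can be oriented so that its tangents are almost everywhere u-vectors. It is *narrow* if its slope $d\varphi/dr$ lies in $[\kappa,3/\kappa]$. The images of these curves under $I$ are the *s-curves* and *narrow s-curves*. For small $\alpha_0$, u-curves are uniformly transverse to narrow s-curves.

We measure subsets of u-curves with $|d\psi|$, and subsets of s-curves with its time reversal. Both lengths are written $|\cdot|$ and are comparable to Euclidean length. We only use curves that are narrow or do not wind around the cylinder, so all lengths are at most $C$.

Let $\tau\ge\kappa$ be the free flight, and let the index $1$ refer to the next collision. The standard formula for $DT$ [CM, §2.11] gives
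$$\begin{aligned}-\cos\varphi_1\,dr_1&=(\tau+\xi)\,d\psi,&\frac{d\varphi_1}{dr_1}&=K_1+\frac{\cos\varphi_1}{\tau+\xi},\\ J:=\Big|\frac{d\psi_1}{d\psi}\Big|&=1+\frac{2K_1(\tau+\xi)}{\cos\varphi_1},&\xi_1&=\frac{\tau+\xi}{J}.\end{aligned}\tag{2.3}$$
Thus $J\ge\Lambda:=1+\kappa^2$ and $1/J\le C\cos\varphi_1$. If $T$ is smooth on a u-curve $W\subset M_i$, then $TW$ is a narrow u-curve. Integrating $\cos\varphi_1|d\varphi_1|\le CL_i|d\psi|$ gives
$$|TW|\le C(L_i|W|)^{1/2}.\tag{2.4}$$
Write $J_n$ for the expansion factor over $n$ steps.

**Lemma 1.** *Suppose $x,x'$ carry u-vectors and hit the same scatterers at times $0,\dots,n$. Put $d_k=d(T^kx,T^kx')$ and $\hat d_k=d_k/\min(\cos\varphi_k,\cos\varphi'_k)$. Then*
$$|\xi_n-\xi_n'|\le\Lambda^{-2n}|\xi_0-\xi_0'|+C\sum_{k=0}^n\Lambda^{-2(n-k)}d_k,$$
$$\Big|\log\frac{J_n(x)}{J_n(x')}\Big|\le C\Big(|\xi_0-\xi_0'|+d_0+\sum_{k=1}^n\hat d_k\Big).$$

*Proof.* With $t=\tau+\xi\ge\kappa/2$ and $s=\cos\varphi_1/(2K_1)$, we have $\xi_1=ts/(t+s)$ and $J=1+t/s$. The first function is $\Lambda^{-2}$-Lipschitz in $t$ and $1$-Lipschitz in $s$. The function $\log J$ is $1$-Lipschitz in $\log t$ and in $\log s$. Finally, $|\tau_k-\tau_k'|\le d_k+d_{k+1}$. Iterate and sum. ∎

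### 2.3 Growth of curves

In $M_i$, let $S$ consist of $\{\cos\varphi=0\}$ and all points whose ray is tangent to another scatterer within distance $H_i$ of $O_i$. We include such a ray even if it is blocked before the tangency. The tangent rays form at most $CL_i^2$ curves. These have slope $-K-\cos\varphi/t$, where $t\ge\kappa$ is the distance to the tangency, so they are narrow s-curves. The map $T$ is smooth off $S$.

The lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$, divide $M_i$ into *strips*. Let $\hat S$ be the union of $S$ and these lines. Two points of a narrow curve inside one strip satisfy $\hat d\le Cd^{1/3}$.

To form the *pieces* of $TW$, cut $W$ where the next contact is tangential, apply $T$, and cut along strip boundaries. Define the pieces of $T^nW$ inductively. By Lemma 1, $J_n$ varies by at most a factor $C$ on the preimage of a piece.

**Lemma 2.** *There are $k_0$, $\theta_0<1$ and $c>0$ such that, with $\delta_i=cL_i^{-9}$, every u-curve $W\subset M_i$ satisfies*
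$$\sum_{V\text{ piece of }TW}\ \sup_{T^{-1}V}\frac1J\le\begin{cases}\theta_0&\text{if }|W|\le\delta_i,\\ CL_i^2&\text{always.}\end{cases}$$

*Proof.* Tangencies cut $W$ into at most $CL_i^2$ arcs. The image of an arc meets each strip in at most one piece. Each arc therefore contributes at most $1+C\sum k^{-2}$, which proves the second bound.

Suppose $|W|\le\delta_i$. By (2.4), each image has length at most $C(L_i\delta_i)^{1/2}$. At each cut point, at least one adjacent arc has an image ending on $\{\cos\varphi=0\}$. A short image cannot do this at both ends. So all arcs but at most one have such an end, and together they contribute at most $CL_i^2(L_i\delta_i)^{1/4}$.

The remaining image lies either in the central strip or in $\{\cos\varphi\le2k_0^{-2}\}$. It contributes at most $\Lambda^{-1}$ or $C/k_0$, respectively. Choose $k_0$ large and then $c$ small. ∎

Put $\lambda=\Lambda^{1/5}$ and
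$$\varepsilon(x)=\inf_{n\ge0}\lambda^nd(T^nx,S),\qquad\hat\varepsilon(x)=\inf_{n\ge0}\lambda^nd(T^nx,\hat S).$$

**Lemma 3.** *Let $W$ be a u-curve in $M_i\cap\{|\varphi|\le\pi/2-\delta\}$. For $t>0$ and $N\ge0$,*
$$\big|\{x\in W:\inf_{n\ge N}\lambda^nd(T^nx,S)<t\}\big|\le CL_i^C\delta^{-1}\lambda^{-N/2}\,t.$$
*The same holds for $\hat S$ if $W$ is increasing and makes an angle at least $\alpha_0/4$ with the horizontal.*

*Proof.* Let $Z_n=\sum_V\sup 1/J_n$, summed over the pieces of $T^nW$. For a curve $V\subset M_j$, the sum in Lemma 2 is at most $\theta_0+CL_j^{11}|V|$. Bounded distortion gives $\sum_V|V|\sup1/J_n\le C$. By (2.2),
$$Z_{n+1}\le\theta_0Z_n+C(L_i(n+1))^C,$$
so $Z_n\le C(L_i(n+1))^C$.

By transversality, a piece in $M_j$ meets the $t$-neighbourhood of $\hat S$ in length at most $CL_j^2t$. Hence, for $n\ge1$,
$$|\{x\in W:d(T^nx,\hat S)<t\}|\le C(L_i(n+1))^Ct.$$
For $n=0$, transversality gives the bound $CL_i^2t/\delta$ in both cases of the lemma. Replace $t$ by $\lambda^{-n}t$ and sum over $n\ge N$. ∎

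By Fubini, $\varepsilon\ge\hat\varepsilon>0$ almost everywhere.

### 2.4 Stable curves and unstable leaves

A *stable curve* is a curve $\gamma$ such that, for all $n\ge0$, $T^n$ is smooth on $\gamma$ and $T^n\gamma$ is a narrow s-curve. Two points of a stable curve hit the same scatterers and satisfy
$$d(T^nx,T^ny)\le C\Lambda^{-n}d(x,y),\qquad|\varepsilon(x)-\varepsilon(y)|\le Cd(x,y).\tag{2.5}$$
Call $x$ *regular* if $T$ is smooth along its forward orbit and $\liminf\lambda^nd(T^nx,S)>0$. If one point of a stable curve is regular, then all its points are.

**Lemma 4.** *(a) If $\varepsilon(x)>0$, there is a stable curve $\gamma(x)$ extending a length $c_1\varepsilon(x)$ on each side of $x$.*

*(b) Two stable curves through a regular point coincide near that point. In particular, they do not cross.*

*(c) Stable curves are graphs over $r$ with $C$-Lipschitz slope.*

*Proof.* (a) Pull back a segment of slope $-1$ through $T^nx$, one step at a time. At time $k$, keep the part within length $c_1\varepsilon(x)\Lambda^{-k}$ of $T^kx$. The full length is always available, because $T^{-1}$ expands s-curves by $\Lambda$ and $T$ is a diffeomorphism on the disc of radius $\varepsilon(x)\lambda^{-k}$ about $T^kx$. Let $n\to\infty$ and apply Arzelà–Ascoli.

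(b) Take one point on each curve, on a common vertical line very close to the regular point $x$. By (2.5) and induction, the images of the segment joining them stay so close to the orbit of $x$ that they are never cut. Their lengths grow exponentially unless the two points are equal.

(c) Reverse time and apply the first estimate of Lemma 1, starting arbitrarily far in the past. Then use the slope formula in (2.3). ∎

**Lemma 5.** *Let $V,V'$ be $C^1$ u-curves, let $Z\subset V$ be a Borel set of regular points, and let $h:Z\to V'$ be strictly monotone. Suppose each $x\in Z$ is joined to $hx$ by a stable curve. Then*
$$Jh(x)=\lim_n\frac{J_n(x)}{J_n(hx)}\in(0,\infty)$$
*exists, and $|hB|=\int_BJh$ for Borel $B\subset Z$.*

*Proof.* The limit exists by Lemma 1 and (2.5). Apart from a countable set, every $x\in Z$ is a non-isolated continuity point of $h$. Fix such an $x$ and let $y\to x$ in $Z$.

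Let $l_k,l_k'$ be the lengths of $T^k[x,y]$ and $T^k[hx,hy]$. Let $n$ be the first time that $\max(l_n,l_n')\ge\lambda^{-4n}$. By regularity, neither arc is cut by a tangency before time $n$, and $n\to\infty$ as $y\to x$. By (2.2) and (2.4), $l_n+l_n'=O(n\lambda^{-2n})$. For both arcs we thus have $\sum_{k\le n}\hat d_k=O(n\lambda^{-n})$. Lemma 1 gives
$$l_n\sim J_n(x)l_0,\qquad l_n'\sim J_n(hx)l_0'.$$
Length is the increment of $\psi$ between endpoints, so (2.5) gives $|l_n-l_n'|\le C\lambda^{-5n}$. Hence $l_n\sim l_n'$, and $l_0'/l_0\to Jh(x)$.

Thus $h$ is differentiable relative to $Z$ off a countable set, with absolute derivative $Jh$. The one-dimensional area formula concludes the proof. ∎

If $\hat\varepsilon(Ix)>0$, the *leaf* $W(x)$ is the maximal open curve through $x$ such that, for all $n\ge0$, $T^{-n}$ is smooth on it and $T^{-n}W(x)$ is a narrow u-curve in one strip. By the time reversal of Lemma 4, leaves are well defined, have $C$-Lipschitz slope, and partition $M$ mod 0. The leaf $W(Tx)$ is the piece of $TW(x)$ containing $Tx$.

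Let $\ell(x)$ be the length from $x$ to the nearer end of $W(x)$, with $\ell=0$ off the leaves. The proof of Lemma 4(a) gives $\ell(x)\ge c\hat\varepsilon(Ix)$. Lemma 3 with $\delta=t^{1/2}$ and Fubini then give
$$\mu(M_i\cap\{\ell<t\})\le CL_i^Ct^{1/2}.\tag{2.6}$$

**Lemma 6.** *The conditional probability $\mu_W$ of $\mu$ on almost every leaf $W$ has a density $\varrho_W$ with $|\log\varrho_W(x)-\log\varrho_W(y)|\le Cd(x,y)^{1/3}$. In particular, $\varrho_W\asymp1/|W|$.*

*Proof.* Consider the leaves meeting a vertical line $\{r=r_0\}$. Countably many such families exhaust the leaves. Let $h_r$ slide points along leaves from this line to the vertical line at $r$. By the time reversal of Lemma 5 and Fubini, $\mu$ on these leaves equals $\cos\varphi\,Jh_r(\varphi_0)\,dr\,d\varphi_0$.

For two points $x,y$ of one leaf, the ratio of these Jacobians is $\lim J_n(Iy)/J_n(Ix)$, computed on vertical vectors. Lemma 1, with $\xi_0=\xi_0'=0$ and $\hat d_k\le Cd_k^{1/3}$, bounds its logarithm by $Cd(x,y)^{1/3}$. The factors $\cos\varphi$ and $dr/d\psi$ obey the same bound. ∎

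Let $\mathcal F_0$ be the σ-algebra of unions of leaves. Put $\mathcal F_n=T^{-n}\mathcal F_0$, and let $E_n$ be the corresponding conditional expectation. The $\mathcal F_n$ increase, $i_n$ is $\mathcal F_n$-measurable, and $E_n(f\circ T^n)=(E_0f)\circ T^n$. The atoms of $\mathcal F_n$ are arcs of length at most $C\Lambda^{-n}$, so the $\mathcal F_n$ generate the Borel sets mod 0.

## 3. A Poincaré inequality

A *future function* is a Borel function $F$ on $M$ that is constant on every stable curve and belongs to each $L^2(M_i)$. Write $\nabla f=f\circ T-f$. For a future function, let $\bar F_i$ be its $\mu$-average over $M_i$, and put
$$u=E_0F,\qquad \mathcal E_i^2=\sum_jD_{ij}^{-3}\int_{M_j}\big(|\nabla u|^2+|\nabla F|^2\big)\,d\mu.$$
Note that $\mathcal E_j\le D_{ij}^{3/2}\mathcal E_i$.

**Theorem C.** *There is $C_*=C_*(\kappa)$ such that every future function satisfies*
$$\|u-\bar F_i\|_{L^{3/2}(M_i)}\le C_*L_i^{C_*}\mathcal E_i,\qquad|\bar F_i-\bar F_j|\le C_*(L_iD_{ij})^{C_*}\mathcal E_i.$$

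We compare the values of $u$ first on nearby leaves, then on all long leaves of one scatterer, and then everywhere. The error in each comparison is measured by
$$e=\sum_{n\ge0}\theta^n\big(E_0|\Delta_nF|^2\big)^{1/2},\qquad\Delta_n=E_{n+1}-E_n,\qquad\theta=\lambda^{-1/8}.$$
Like $u$, the function $e$ is constant on leaves. Set $e=\infty$ on the null set of leaves where Lemma 6 fails or $F\notin L^2(\mu_W)$.

We have
$$E_nF-u=\sum_{k<n}\nabla u\circ T^k-E_n\sum_{k<n}\nabla F\circ T^k.$$
By invariance of $\mu$ and (2.2), the right side has $L^2(M_i)$ norm at most $C(L_i(n+1))^C\mathcal E_i$. Therefore
$$\|e\|_{L^2(M_i)}\le CL_i^C\mathcal E_i.\tag{3.1}$$

In Sections 3.1 and 3.2, fix $i$ and $0<\delta\le\delta_i$. Cut $M_i\cap\{|\varphi|\le\pi/2-\delta\}$ along a vertical line to obtain a rectangle $\mathcal R$. Put $A=\delta^{-C_1}$, with $C_1$ so large that $A$ exceeds the factor $CL_i^C/\delta$ of Lemma 3 and dominates the fixed multiplicative constants below. Then
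$$|V\cap\{\varepsilon<t\}|\le At\tag{3.2}$$
for every u-curve $V\subset\mathcal R$. Similarly,
$$|V\cap\{\ell<t\}|\le At\tag{3.3}$$
for every decreasing curve $V\subset\mathcal R$ making an angle at least $\alpha_0/4$ with the horizontal.

### 3.1 Leaves joined by stable curves

Fix a small constant $c_2$. A *$b$-bridge* between leaves $W,W'$ is a quadrilateral in $\mathcal R$ with two properties:

- It is bounded by arcs $V\subset W$, $V'\subset W'$ and by two stable curves made of regular points.
- Every narrow s-curve inside it has length at most $c_2b$.

Its *weight* is $|V\cap\{\varepsilon\ge2b\}|$.

**Lemma 7.** *Suppose $W,W'$ are joined by a $b$-bridge of weight at least $A^{-20}$, where $A^{-20}\le b\le1$. Then*
$$|u(W)-u(W')|\le A^C\big(e(W)+e(W')\big).$$

*Proof.* Let $Z=V\cap\{\varepsilon\ge b/2\}$. For $x\in Z$, the curve $\gamma(x)$ is too long to end inside the bridge and cannot cross its stable sides. It therefore meets $V'$ at a point $hx$. By (2.5), $|\varepsilon(hx)-\varepsilon(x)|\le b/8$. The same argument from $V'$ shows that $hZ\supset V'\cap\{\varepsilon\ge3b/4\}$.

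Along the orbits of $x$ and $hx$ we have $\hat d_k\le C\lambda^{-4k}$. Lemma 1 gives
$$|\log Jh|\le C,\qquad\Big|\log Jh(x)-\log\frac{J_N(x)}{J_N(hx)}\Big|\le C\lambda^{-N}.\tag{3.4}$$

On $W$, define $\beta=1_V\min\{1,(\varepsilon/b-1)_+\}$. On $W'$, define $\beta'=(\beta/Jh)\circ h^{-1}$ on $hZ$ and $\beta'=0$ elsewhere. Since $F\circ h=F$, Lemma 5 gives
$$\int_WF\beta=\int_{W'}F\beta',\qquad\int_W\beta=\int_{W'}\beta'\ge A^{-20}.\tag{3.5}$$
The functions $f=\beta/\varrho_W$ and $f'=\beta'/\varrho_{W'}$ are bounded by $C$. We claim that
$$\|f-E_nf\|_{L^2(\mu_W)}+\|f'-E_nf'\|_{L^2(\mu_{W'})}\le A^C\theta^n.\tag{3.6}$$
Granting this, orthogonality of martingale differences gives
$$\Big|\int_WF\beta-u(W)\int_W\beta\Big|=\Big|\sum_{n\ge0}\int\Delta_nF\,\Delta_nf\,d\mu_W\Big|\le A^Ce(W).$$
The same holds on $W'$, and (3.5) yields the lemma.

To prove (3.6), let $N=\lfloor n/2\rfloor$. We may assume $\lambda^{-N}\le b/A$, since otherwise the bound is trivial. On each leaf, discard the $\mathcal F_n$-atoms containing the endpoints of $V$ or $V'$. Discard also the points of these arcs at which
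$$\inf_{k>N}\lambda^kd(T^k\cdot,S)<3b.$$
By Lemmas 3 and 6, the discarded set has conditional probability at most $A^C\theta^{2n}$. It suffices to show that $\beta$ and $\beta'$ oscillate by at most $C\lambda^{-N}$ on the remaining part of each atom. Lemma 6 then handles the densities.

Two points $y,y'$ of one atom satisfy
$$d(T^ky,T^ky')\le C\Lambda^{k-2N}\qquad(k\le N).\tag{3.7}$$
If neither was discarded, the times $k>N$ do not affect $\min(\varepsilon,2b)$. Its values at $y,y'$ then differ by at most $C\lambda^{-4N}$. This proves the assertion for $\beta$.

Now let $y,y'\in V'$ be two such points, with $\beta'(y)>0$. Then $\varepsilon(y)\ge7b/8$ and $\varepsilon(y')\ge3b/4$. Hence $y=hx$ and $y'=hx'$ for some $x,x'\in Z$. For $k\le N$,
$$d(T^kx,T^kx')\le Cc_2b\Lambda^{-k}+C\Lambda^{k-2N}.$$
This is a small fraction of $d(T^kx,S)\ge b\lambda^{-k}$. By induction, $T^N$ is smooth on the arc $[x,x']\subset V$. Its image at time $N$ has length at most $C\Lambda^{-N}$, so $x,x'$ also satisfy (3.7).

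By (2.5), the times $k>N$ do not affect $\min(\varepsilon,2b)$ at $x,x'$ either. Thus $|\beta(x)-\beta(x')|\le C\lambda^{-N}$. Apply Lemma 1 up to time $N$ to the pairs $x,x'$ and $y,y'$, using that leaves have Lipschitz slope. With (3.4), this gives $|\log Jh(x)-\log Jh(x')|\le C\lambda^{-N}$. The assertion for $\beta'$ follows. ∎

### 3.2 Long leaves on one scatterer

Set
$$\rho=A^{-16},\qquad a=A^{-2}\rho,\qquad\eta=A^{-5}\rho.$$
Consider points $p\in\mathcal R$ at distance at least $10\rho$ from $\partial\mathcal R$.

- Call $p$ *s-good* if every narrow u-curve in $B(p,5\rho)$ meets $\{\varepsilon<2A^3\rho\}$ in length at most $\eta$.
- Call $p$ *u-good* if every narrow s-curve in $B(p,5\rho)$ meets $\{\ell<a\}$ in length at most $\eta$.
- Call $p$ *bad* if it is neither.

**Lemma 8.** *The bad points can be covered by discs of total diameter at most $4A^{-2}$.*

*Proof.* Take a maximal $A\rho$-separated set of bad points. Write $p\prec p'$ if $p'-p$ is within angle $\alpha_0/2$ of the first quadrant. This is a partial order.

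Given a chain, choose near each of its points a curve violating s-goodness. Join these curves in order by segments. Since the points are $A\rho$-separated, the result is a single u-curve. By (3.2), the chain has at most $2A^4\rho/\eta=2A^9$ points.

Given an antichain, order it by $r$ and join curves violating u-goodness in the same way. The result is a decreasing curve to which (3.3) applies. The antichain has at most $Aa/\eta=A^4$ points.

A finite partially ordered set whose chains have at most $k$ points is a union of $k$ antichains. Our set therefore has at most $2A^{13}$ points. The discs of radius $A\rho$ about them cover all bad points. ∎

**Proposition 9.** *If $W,W'\subset M_i$ are leaves of length at least $\delta$, then*
$$|u(W)-u(W')|\le\delta^{-C}\big(e(W)+e(W')+\|e\|_{L^2(M_i)}\big).$$

*Proof.* Put $\bar e=e(W)+e(W')+A\eta^{-1}\|e\|_{L^2(M_i)}$. The set $\mathcal R\cap\{e>\bar e\}$ has area at most $\eta^2$. Call $x$ *usable* if $\ell(x)\ge a$ and $e(x)\le\bar e$. By (3.3) and Fubini, every disc of radius $\rho$ in $\mathcal R$ contains a usable point.

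We use an elementary fact about non-crossing graphs. If $f\ge0$ on $[-s,s]$ and $f'$ is $C$-Lipschitz, then
$$|f'|\le f(0)/s+2Cs\quad\text{on }[-s,s].\tag{3.8}$$

*Claim: if $p$ is not bad, any two usable points $x,x'\in B(p,2\rho)$ satisfy $|u(x)-u(x')|\le A^C\bar e$.*

Suppose first that $p$ is u-good. By Fubini, every disc of radius $C\eta$ in $B(p,3\rho)$ contains a usable point. So $x$ and $x'$ are joined by a sequence of at most $CA^5$ usable points with consecutive distances at most $C\eta$.

Take consecutive points on distinct leaves. By (3.8), and since $a^2\le\eta$, the two leaves stay within distance $C\eta$ along arcs of length $ca$. Put $b=A\eta$. By (3.2), all of the first arc except for length $2a/A$ has $\varepsilon\ge2b$. The stable curves through such points in the middle half of that arc reach the second leaf. Two of them bound a $b$-bridge of weight at least $ca$. Apply Lemma 7 and sum along the sequence.

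Suppose next that $p$ is s-good, and put $b=A^3\rho$. Consider the curves $\gamma(y)$ with $y\in B(p,5\rho)$ and $\varepsilon(y)\ge2b$. By Lemma 4 and (3.8), their directions in $B(p,20\rho)$ all lie within $CA^{-3}$ of one narrow stable direction $v$.

By (3.3), every rectangle in $B(p,3\rho)$ with sides $\rho$ along $v$ and $A^{-3}\rho$ across $v$ contains a usable point. So $x$ and $x'$ are joined by a sequence of at most $CA^3$ usable points in $B(p,3\rho)$ whose consecutive projections along $v$ differ by at most $Ca/A$.

Take consecutive points $y,y'$ on distinct leaves. The arc of radius $a$ about $y'$ in its leaf projects onto an interval of radius at least $ca$. The stable curves just described drift across $v$ by at most $Ca/A$ within the disc. Hence, for a small constant $c'$, those starting on $W(y)$ within $c'a$ of $y$ meet $W(y')$. By s-goodness, their starting points fill this arc except for length $\eta$. We again obtain a $b$-bridge of weight at least $ca$, and Lemma 7 proves the claim.

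A leaf lies in one strip, so a leaf of length at least $\delta$ lies in $\{|\varphi|\le\pi/2-c\delta^{2/3}\}$. Thus the usable points of $W$ at distance at least $10\rho$ from $\partial\mathcal R$ have $\varphi$-projection of measure at least $c\delta$. By Lemma 8, one of them lies on a horizontal line free of bad points. The same holds for $W'$, and there is also a vertical line free of bad points.

These three lines contain a path of length at most $C$ between the two chosen points. Mark points along it at spacing at most $\rho$, and choose a usable point within $\rho$ of each. Applying the claim at most $C/\rho$ times proves the proposition. ∎

### 3.3 Proof of Theorem C

**Long leaves.** By (2.6) and Chebyshev's inequality, $M_i$ contains a leaf of length at least $cL_i^{-C}$ on which $e\le C\|e\|_{L^2(M_i)}$. Let $u_i$ be the value of $u$ there. Proposition 9 and (3.1) give
$$\|(u-u_i)1_{\{|W(\cdot)|\ge\delta\}}\|_{L^2(M_i)}\le\delta^{-C}\mathcal E_i\qquad(\delta\le\delta_i).\tag{3.9}$$

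**Different scatterers.** Call $i,j$ *neighbours* if the shortest segment between $O_i$ and $O_j$ stays at distance at least $\kappa/4$ from all other scatterers. Boundary points near its two ends are then joined by free flights with $\cos\varphi,\cos\varphi_1\ge1/2$. Since $d\mu=\tau^{-1}\cos\varphi\cos\varphi_1\,dr\,dr_1$, we get
$$\mu(M_i\cap T^{-1}M_j)\ge c/D_{ij}.$$
By (2.6), on at least half of this set both $W(x)$ and $W(Tx)$ have length at least $c(L_iD_{ij})^{-C}$. Average the inequality
$$|u_i-u_j|\le|u_i-u(x)|+|\nabla u(x)|+|u(Tx)-u_j|$$
over that half and use (3.9). For neighbours, this gives
$$|u_i-u_j|\le C(L_iD_{ij})^C\mathcal E_i.\tag{3.10}$$

For general $i\ne j$, let $s_{ij}=\operatorname{dist}(O_i,O_j)-\kappa/2\ge\kappa/2$. If $i,j$ are not neighbours, some third scatterer satisfies $s_{ik}+s_{kj}\le s_{ij}$. Repeated splitting produces a chain of at most $CD_{ij}$ neighbours, all within distance $CD_{ij}$ of $z_i$. Summing along this chain proves (3.10) for all $i,j$.

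**Short leaves.** Let $\sigma(x)$ be the first $n\ge0$ with $|W(T^nx)|\ge\delta_{i_n}$. Iterating Lemma 2 gives $|W\cap\{\sigma\ge n\}|\le C\theta_0^n$ on every leaf $W$. By Lemma 6 and (2.6) with $t=\theta_0^{2n/3}$,
$$\mu(M_i\cap\{\sigma\ge n\})\le CL_i^C\theta_0^{n/3}.$$
On $M_i\cap\{\sigma=n\}$,
$$|u-u_i|\le\sum_{k<n}|\nabla u|\circ T^k+|u\circ T^n-u_{i_n}|+|u_{i_n}-u_i|.$$
By invariance, (2.2), (3.9) and (3.10), the right side has $L^2$ norm at most $C(L_i(n+1))^C\mathcal E_i$ on this set. Passing to the $L^{3/2}$ norm gains the factor $\mu(M_i\cap\{\sigma=n\})^{1/6}$. Summing over $n$ gives
$$\|u-u_i\|_{L^{3/2}(M_i)}\le CL_i^C\mathcal E_i.$$
Since $\bar F_i$ is also the average of $u$ over $M_i$, we may replace $u_i$ by $\bar F_i$ here and in (3.10). ∎

### 3.4 Passing to functions on the plane

For $y\in\mathbb R^2$, let $\iota(y)$ be the index of the nearest centre, with ties broken lexicographically. If $y$ is outside the scatterers, the segment from $y$ to the nearest one is free. Hence, for every $y$ and $k$,
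$$|y-z_{\iota(y)}|\le C+L_k(2|y-z_k|+C)^{1/2}.\tag{3.11}$$
Taking $k=\iota(y)$ shows that the Voronoi cell $\{\iota=i\}$ has diameter at most $CL_i^2$.

Extend a function $\chi$ on the indices to the plane by $\chi(y)=\chi_{\iota(y)}$. Put
$$[\chi]_i=\sup_jD_{ij}^{-C_*}|\chi_j-\chi_i|,\qquad\Omega\chi(y)=\operatorname{osc}_{\bar B(y,1)}\chi.$$
Then
$$\Omega\chi(y)\le CL_{\iota(y)}^C[\chi]_{\iota(y)},\qquad\operatorname{osc}_\Gamma\chi\le2\int_\Gamma\Omega\chi\tag{3.12}$$
for every segment $\Gamma$ of length at least 1. For the second bound, divide $\Gamma$ into pieces of length between $1/2$ and $1$.

## 4. Proof of Theorem B

Constants may now depend on the configuration. Regard $\bar F$ as a function constant on each $M_i$, and write $g=u-\bar F$. Since $u\circ T=E_1(F\circ T)$ and $T$ preserves $\mu$, every $F\in L^2(\mu)$ satisfies
$$E_0\nabla u=E_0\nabla F,\qquad\|\nabla u\|_2^2=-2\langle u,\nabla u\rangle=-2\langle u,\nabla F\rangle.\tag{4.1}$$

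Call $j$ *outer* if $D_{0j}\ge R$. Let $F(x)=1$ if the orbit $x,Tx,\dots$ meets $M_0$ before any outer scatterer, and let $F(x)=0$ otherwise. This is a future function supported on finitely many $M_i$.

The function $\nabla F$ equals $-1$ on a subset of $M_0$ of measure $p_R$. It takes values in $\{0,1\}$ on outer scatterers and vanishes elsewhere. Its integral is zero, so $\|\nabla F\|_2^2=2p_R$. Moreover, $\langle w,\nabla F\rangle=-p_R$ for every $w$ equal to $1$ on $M_0$ and $0$ on outer scatterers. Taking $w=u$ in this identity and using (4.1) gives $\|\nabla u\|_2^2=2p_R$. Thus
$$\sum_i\mathcal E_i^2\le Cp_R.$$
By Cauchy–Schwarz and (2.1),
$$Q_R:=\sum_{D_{0i}\le CR}\frac{L_i^C\mathcal E_i}{D_{0i}}\le C(p_R\log R)^{1/2}.\tag{4.2}$$

**Upper bound.** Let $w=(1-\log D_{0i}/\log R)_+$ on $M_i$. The involution $IT$ preserves $\mu$ and exchanges the two ends of a flight. Hence $\langle w,\bar F\circ T\rangle=\langle w\circ T,\bar F\rangle$. With (4.1), this gives
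$$p_R=-\langle w,\nabla g\rangle-\langle w,\nabla\bar F\rangle=\langle\nabla w,g\circ T\rangle+\tfrac12\langle\nabla w,\nabla\bar F\rangle.$$
On a flight that starts or ends at $O_i$, we have $|\nabla w|\le CL_i^2/(D_{0i}\log R)$. Also $\nabla w=0$ on such a flight unless $D_{0i}\le CR$. Theorem C therefore gives $p_R\le CQ_R/\log R$. By (4.2), $p_R\le C/\log R$.

Letting $R\to\infty$ shows that almost every point of $M_0$ returns to $M_0$. The same holds for every $M_i$. These sets have finite measure, so $T$ is conservative.

**Lower bound.** For large $R$, (3.11) shows that the extension of $\bar F$ to the plane falls from $1$ to $0$ along every segment of length $2R$ from $z_0$. Apply (3.12) and average over directions:
$$1\le C\int_{|y-z_0|\le2R}\frac{\Omega\bar F(y)}{|y-z_0|}\,dy\le CQ_R.$$
By (4.2), $p_R\ge c/\log R$.

**Ergodicity.** Let $w>0$ be integrable and constant on each $M_i$. Let $f$ be Lipschitz and supported in one $M_i$. By Hopf's ratio ergodic theorem, the ratios of the Birkhoff sums of $f$ and $w$ converge almost everywhere, both for $T$ and for $T^{-1}$. Both limits equal the conditional expectation of $f/w$, under $w\mu$, on the invariant σ-algebra.

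Let $F$ be the upper limit of the forward ratios, set to zero where the denominators stay bounded. By (2.5), $F$ is a future function. The backward limit is constant on leaves, so $u=F$ almost everywhere. Both functions are invariant, so $\mathcal E_i=0$, and Theorem C shows that $F$ is constant. Such $f$ span a dense subspace of $L^1(\mu)$. Hence $T$ is ergodic. ∎

## 5. Proof of Theorem A

Constants may now depend on $\mathbb P$. The lattice case reduces to the $\mathbb R^2$ case by adding an independent uniform shift.

### 5.1 The environment seen from the particle

Let $\mathbb P_0$ be the Palm law, under which a scatterer $O_0$ has centre $z_0=0$. Let $\nu$ be the normalization of $\mathbb P_0(d\omega)\mu(dx)$ on pairs with $x\in M_0$. We identify functions on this space with translation invariant functions of $(\omega,x)$, $x\in M$. Then $T$ acts by a collision followed by recentring. A statement holding $\nu$-almost everywhere holds for $\mathbb P$-almost every $\omega$ and $\mu$-almost every $x$.

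We use the mass transport identity
$$\mathbb E_0\sum_jf(\omega,0,j)=\mathbb E_0\sum_jf(\omega,j,0)$$
for translation invariant $f\ge0$. It shows that $T$ preserves $\nu$, that $L_0$ has all moments, and that $\mathbb E_0\mathcal E_0^2\le C(\|\nabla u\|_2^2+\|\nabla F\|_2^2)$. Norms now refer to $\nu$. Theorem C and Hölder's inequality give
$$\|u-\bar F\|_{3/2}+\|[\bar F]_0\|_{3/2}\le C\big(\|\nabla u\|_2+\|\nabla F\|_2\big)\tag{5.1}$$
for translation invariant future functions.

By Theorem B, a $T$-invariant function depends only on $\omega$. It is translation invariant, hence constant. So $\nu$ is ergodic. We include $\omega$ in every $\mathcal F_n$, and (4.1) then holds for $\nu$.

### 5.2 Martingale and corrector

Let $\zeta=z_{i_1}-z_{i_0}$ and $Y_n=\sum_{k<n}\zeta\circ T^k$. The vector $\zeta$ has all moments. Since $\zeta\circ IT=-\zeta$, it has mean zero. For $s>0$, define
$$F_s=\sum_{n\ge0}(1+s)^{-n-1}\zeta\circ T^n.$$
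By (2.2), the series converges on every nonsingular orbit. Its components are future functions, and
$$\nabla F_s=sF_s-\zeta.$$
We have $\|sF_s\|_2\le\|\zeta\|_2$. By the mean ergodic theorem, $sF_s\to0$ in $L^2$ as $s\to0$.

Time reversal gives $\langle\bar F_s,\zeta\rangle=-\frac12\langle\nabla\bar F_s,\zeta\rangle$. Write $u_s=E_0F_s$ and $g_s=u_s-\bar F_s$, so that $\nabla\bar F_s=\nabla u_s-\nabla g_s$. By (4.1), (5.1) and $\zeta\in L^3$,
$$\tfrac12\|\nabla u_s\|_2^2+s\|u_s\|_2^2=\langle u_s,\zeta\rangle=\langle g_s,\zeta\rangle-\tfrac12\langle\nabla\bar F_s,\zeta\rangle\le C(\|\nabla u_s\|_2+1).$$
Thus $\nabla u_s$ is bounded in $L^2$, uniformly in $s$.

By weak compactness and Mazur's lemma, there are finite convex combinations $F^{(k)}$ of the $F_s$ with $s\le1/k$, and a function $m$, such that
$$\zeta+\nabla F^{(k)}\to0,\qquad\zeta+\nabla u^{(k)}\to m\qquad\text{in }L^2.\tag{5.2}$$
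The function $m$ is $\mathcal F_1$-measurable, and $E_0m=0$ by (4.1). So
$$\mathcal M_n=\sum_{j<n}m\circ T^j$$
is a martingale with stationary ergodic increments.

Apply (5.1) to the differences $F^{(k)}-F^{(l)}$. It follows that $g^{(k)}=u^{(k)}-\bar F^{(k)}$ converges in $L^{3/2}$ to some $g$. It also follows that the increments $\bar F^{(k)}_j-\bar F^{(k)}_i$ converge to the increments of a function $\chi$ on the indices. These increments are translation invariant, and
$$\|[\chi-\bar F^{(k)}]_0\|_{3/2}\to0.\tag{5.3}$$
Taking limits in $\nabla u^{(k)}=\nabla\bar F^{(k)}+\nabla g^{(k)}$ and summing gives
$$\mathcal M_n=Y_n+\chi_{i_n}-\chi_{i_0}+g\circ T^n-g.\tag{5.4}$$

Let $\Sigma_0=\int m\otimes m\,d\nu$. By Birkhoff's theorem, almost surely,
$$\frac1n\sum_{j<n}E_0(m\otimes m)\circ T^j\to\Sigma_0,\qquad\frac1n\sum_{j<n}E_0\big(|m|^21_{|m|>t\sqrt n}\big)\circ T^j\to0\quad(t>0).$$
These are the conditional variance and Lindeberg hypotheses of the martingale invariance principle [JS, Theorem VIII.3.33].

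Fix a typical $\omega$ and a set $B\in\mathcal F_l$ of positive measure inside one $M_i$. Under $\mu(\cdot\mid B)$, the variables $m\circ T^j$, $j\ge l$, are square integrable martingale differences. Hence
$$n^{-1/2}\mathcal M_{\lfloor nt\rfloor}\ \Longrightarrow\ \text{Brownian motion with covariance }\Sigma_0.\tag{5.5}$$
Mixtures of these initial laws are dense in total variation among probability laws absolutely continuous with respect to $\mu$. So (5.5) holds for all such laws.

### 5.3 The corrector is negligible

Fix a small $\eta>0$. By (3.12) and integration over Voronoi cells,
$$\mathbb E\,\Omega(\chi-\bar F^{(k)})(0)\le C\,\mathbb E_0\big(L_0^C[\chi-\bar F^{(k)}]_0\big).$$
By (5.3), we can fix $k$ so that $\tilde\chi=\chi-\bar F^{(k)}$ satisfies
$$\mathbb E\,\Omega\tilde\chi(0)\le\eta^3.\tag{5.6}$$

Extend $Y$ to real times by linear interpolation. Put
$$G=|\bar F^{(k)}+g|+|\zeta|+\operatorname{osc}_{[z_{i_0},z_{i_1}]}\tilde\chi.$$
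The last term is at most $CL_0^C[\tilde\chi]_0$, so $|\zeta|G\in L^1(\nu)$. By (5.4), for all $t,t'\ge0$,
$$\big|(Y_t-\mathcal M_{\lfloor t\rfloor})-(Y_{t'}-\mathcal M_{\lfloor t'\rfloor})\big|\le|\tilde\chi(Y_t)-\tilde\chi(Y_{t'})|+G\circ T^{\lfloor t\rfloor}+G\circ T^{\lfloor t'\rfloor}.\tag{5.7}$$

Let $R=\sqrt n+\max_{t\le n}|Y_t|$. The statements in the next three steps hold almost surely for all large $n$. The constants $C$ in them are absolute.

**Step 1: a grid on which $\tilde\chi$ is nearly constant.** By the spatial ergodic theorem,
$$\int_{[-2R,2R]^2}\Omega\tilde\chi\le17\eta^3R^2.$$
Call a horizontal or vertical segment crossing this square *good* if the integral of $\Omega\tilde\chi$ along it is at most $8\eta R$. In either direction, the coordinates of the other segments have measure at most $3\eta^2R$. Let $\mathcal U$ be the union of the good segments. Every horizontal segment meets every vertical one, so (3.12) gives $\operatorname{osc}_{\mathcal U}\tilde\chi\le C\eta R$.

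Call a time $t\le n$ *good* if $\tilde\chi(Y_t)\in\tilde\chi(\mathcal U)$ and $G\circ T^{\lfloor t\rfloor}\le\eta R$. By (5.7), the values of $Y_t-\mathcal M_{\lfloor t\rfloor}$ at good times differ by at most $C\eta R$.

**Step 2: good times occur frequently.** Call $y\in\mathbb R^2$ *central* if the average of $\Omega\tilde\chi$ on every horizontal segment centred at $y$ is at most $\eta$. By (5.6) and the maximal ergodic inequality, the origin is central with $\mathbb P$-probability at least $1-C\eta^2>0$.

Hence, for some finite $b$, the following event $\mathcal X$ has positive $\nu$-measure: $G\le b$, and the Voronoi cell of $z_0$ contains a positive area of central points within distance $b$ of $z_0$. The horizontal segment through a central point of the square is good. So every integer time up to $n$ at which the orbit visits $\mathcal X$ is good. By Birkhoff's theorem, every $t\le n$ is within $\eta n/2$ of such a time.

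**Step 3: the particle cannot travel far without a good time.** The steps with $G>\eta R$ have total length at most
$$\frac1{\eta R}\sum_{j\le n}\big(|\zeta|G\,1_{G>\eta\sqrt n}\big)\circ T^j=\frac{o(n)}R=o(R).$$
Suppose a portion of the path has diameter at least $\eta R$. Its projection on one coordinate axis has length at least $\eta R/2$. Times that are not good account for at most $3\eta^2R+o(R)$ of this projection. The portion therefore contains a good time.

**Conclusion.** Start at any $t\le n$ and move toward the good time provided by Step 2. By Step 3, we find a good time $t'$ with $|t-t'|\le\eta n/2$ and $|Y_t-Y_{t'}|\le\eta R$. Apply this both to $t$ and to $0$. We obtain
$$\max_{j\le n}|Y_j-\mathcal M_j|\le C\eta R+2\max_{\substack{j,l\le n\\|j-l|\le\eta n}}|\mathcal M_j-\mathcal M_l|.\tag{5.8}$$
For small $\eta$, this implies $R\le2\sqrt n+10\max_{j\le n}|\mathcal M_j|$. Use (5.5), let $n\to\infty$, and then let $\eta\to0$ along a sequence. For almost every $\omega$ and every absolutely continuous initial law,
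$$n^{-1/2}\max_{j\le n}|Y_j-\mathcal M_j|\to0\quad\text{in probability.}$$
Thus (5.5) holds with $Y$ in place of $\mathcal M$.

### 5.4 Nondegeneracy

Suppose $v\cdot m=0$ almost surely for some unit vector $v$. Apply Theorem C to the future functions $v\cdot(z_{i_0}+F^{(k)})$. By (5.2), their energies $\mathcal E_0$ tend to zero in $L^2(\mathbb P_0)$. Hence $v\cdot(z_j+\chi_j)$ does not depend on $j$.

With $\tilde\chi$ as in (5.6), it follows that
$$v\cdot\tilde\chi(y)=\text{const}-v\cdot y-v\cdot\big(z_{\iota(y)}-y+\bar F^{(k)}_{\iota(y)}\big).$$
Under $\mathbb P$, the law of the last term does not depend on $y$. Therefore
$$t^{-1}v\cdot\big(\tilde\chi(tv)-\tilde\chi(0)\big)\to-1\quad\text{in probability.}$$
But (3.12) and (5.6) bound the expected absolute value of this quantity by $2\eta^3<1$. This contradicts Fatou's lemma, so $\Sigma_0$ is positive definite.

### 5.5 Continuous time

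Every ray meets a scatterer. Otherwise, slide its initial segment of length $t$ sideways until it touches one. By (3.11), this happens within distance $O(t)$. For large $t$, the resulting free segment contradicts $H_j\le L_0D_{0j}^{1/2}$.

An absolutely continuous initial law for the flow therefore induces a law at the first collision that is absolutely continuous with respect to $\mu$. Let $t_n$ be the time of the $n$th collision, and put $\bar\tau=\int\tau\,d\nu\in(0,\infty)$. Almost surely, $t_n/n\to\bar\tau$. Since $\tau\in L^2(\nu)$, we also have $\max_{j\le n}\tau\circ T^j=o(\sqrt n)$.

During a flight, the particle stays within distance $\tau+C$ of the centre of the scatterer it has just left. The invariance principle for $Y$ and this time change give Theorem A, with
$$\Sigma=\frac1{\bar\tau}\int m\otimes m\,d\nu.\qquad∎$$
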